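\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{corom}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem*{clai}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tO}{\widetilde O}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Hyperbolicity or robust nonhyperbolic measures]{Hyperbolicity or robust nonhyperbolic measures for area-preserving diffeomorphisms in the $C^2$ topology}
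\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^2$-open and dense set of area-preserving diffeomorphisms of a closed surface consists of Anosov diffeomorphisms and of diffeomorphisms with a nonhyperbolic ergodic measure. This settles a conjecture of D\'\i az and Gorodetski, also posed by Bochi, Bonatti and D\'\i az, for area-preserving maps in the $C^2$ topology. More precisely, if such a map is not Anosov but all its ergodic measures are hyperbolic, then a $C^2$-small perturbation creates an elliptic periodic orbit.

The proof rests on a criterion that holds for every $C^2$ diffeomorphism in every dimension: a nonhyperbolic chain transitive set supports a nonhyperbolic ergodic measure, unless there are short periodic pseudo-orbits that are almost exponentially close to being nonhyperbolic periodic orbits.
\end{abstract}

\maketitle

\section{Introduction}

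\subsection{General context}

An ergodic measure of a diffeomorphism is \emph{hyperbolic} if none of its Lyapunov exponents vanishes. Uniform hyperbolicity forces all ergodic measures to be hyperbolic. The converse is false \cite{CLR}, but it is expected to hold for most systems.

For a closed manifold $M$, let $\cH^r(M)\subset\Diff^r(M)$ be the set of Axiom~A diffeomorphisms without cycles. Let $\cZ^r(M)$ be the $C^r$-interior of the set of diffeomorphisms that have a nonhyperbolic ergodic measure. The following is Question~1 of Bochi, Bonatti and D\'\i az \cite{BBD}. A positive answer was conjectured by D\'\i az and Gorodetski \cite{DG}; see also \cite[Conjecture~1]{CCGWY}.

\begin{ques}\label{q.main}
Is $\cH^r(M)\cup\cZ^r(M)$ dense in $\Diff^r(M)$?
\end{ques}

The first examples in $\cZ^r(M)$ come from \cite{GIKN,KN}. Most later progress concerns $r=1$. By \cite{BBD}, the set $\cZ^1(M)$ is dense among the diffeomorphisms with a robust heterodimensional cycle. By \cite{CCGWY}, $C^1$-generically every nonhyperbolic homoclinic class supports a nonhyperbolic ergodic measure. For symplectic maps, the $C^1$ question is answered by Newhouse's dichotomy between Anosov diffeomorphisms and quasi-elliptic periodic points \cite{Ne}.

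For $r\ge2$ the $C^1$ perturbation lemmas are not available. Li and Turaev \cite{LT} produce robust cycles by $C^r$-small perturbations, but they start from a given cycle of coindex one. The closest earlier result that we know is Hayashi's trichotomy \cite{Ha}: a generic $C^2$ diffeomorphism is hyperbolic, or has zero Lyapunov exponents, or acquires a homoclinic bifurcation after a perturbation. That perturbation is small only in the $C^1$ topology. For area-preserving maps, the smooth closing lemmas \cite{AI,CPZ,EH} create periodic orbits, but they do not make them nonhyperbolic.

We answer Question~\ref{q.main} for area-preserving maps and $r=2$. Let $S$ be a closed connected surface with a smooth area form $\omega$. Let $\Diff^2_\omega(S)$ be the space of $C^2$ diffeomorphisms that preserve $\omega$, with the $C^2$ topology. In this space the uniformly hyperbolic maps are the Anosov diffeomorphisms. Let $\cZ^2_\omega(S)$ be the interior, in $\Diff^2_\omega(S)$, of the set of maps with a nonhyperbolic ergodic measure.

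\begin{theo}\label{t.dichotomy}
The union of the set of Anosov diffeomorphisms and the set $\cZ^2_\omega(S)$ is open and dense in $\Diff^2_\omega(S)$.
\end{theo}

Anosov diffeomorphisms are not dense in this space, and it contains open sets with persistent homoclinic tangencies \cite{Du}. Surfaces carry no heterodimensional cycles, so the mechanism of \cite{BBD} plays no role here. Since the torus is the only closed orientable surface with a continuous line field, we obtain:

\begin{corom}
If $S$ is not the torus, then every diffeomorphism in an open and dense subset of $\Diff^2_\omega(S)$ has a nonhyperbolic ergodic measure.
\end{corom}

We do not settle Question~\ref{q.main} in full. Our perturbation argument does not cover dissipative maps, higher dimensions, or $r\ge3$. Nor do we prove Newhouse's dichotomy in the $C^2$ topology, because the nonhyperbolic measure in Theorem~\ref{t.dichotomy} need not be periodic.

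\subsection{Sharper results}

An \emph{$\epsilon$-chain of length} $n\ge1$ from $x$ to $y$ is a sequence $x=x_0,\dots,x_n=y$ with $d(f(x_{k-1}),x_k)<\epsilon$ for $1\le k\le n$. A compact invariant set $\Lambda$ is \emph{chain transitive} if, for every $\epsilon>0$, any two of its points are joined by an $\epsilon$-chain contained in $\Lambda$. A periodic orbit of an area-preserving map is \emph{elliptic} if its eigenvalues are not real.

\begin{theo}\label{t.main}
Let $f\in\Diff^2_\omega(S)$ have a chain transitive set $\Lambda$ that is not uniformly hyperbolic, and suppose that every ergodic measure supported on $\Lambda$ is hyperbolic. Then there are smooth Hamiltonian diffeomorphisms $\phi$, arbitrarily $C^2$-close to the identity, such that $\phi\circ f$ has an elliptic periodic orbit.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t.dichotomy} from Theorem~\ref{t.main}]
Both sets are open. Let $\cU\subset\Diff^2_\omega(S)$ be open and nonempty. If every element of $\cU$ has a nonhyperbolic ergodic measure, then $\cU\subset\cZ^2_\omega(S)$. Otherwise, take $f\in\cU$ whose ergodic measures are all hyperbolic. The surface is connected and recurrent points are dense, so $S$ is chain transitive. Hence either $f$ is Anosov, or Theorem~\ref{t.main} gives $g\in\cU$ with an elliptic periodic orbit. Elliptic orbits persist and carry nonhyperbolic measures, so $g\in\cZ^2_\omega(S)$.
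\end{proof}

The same argument shows that hyperbolicity of all measures is never a robust property outside the Anosov class.

\begin{corom}
If every map in a $C^2$-neighborhood of $f$ in $\Diff^2_\omega(S)$ has only hyperbolic ergodic measures, then $f$ is Anosov.
\end{corom}

\subsection{A criterion for the existence of nonhyperbolic measures}\label{ss.criterion}

Now let $f$ be any $C^2$ diffeomorphism of a closed $d$-dimensional Riemannian manifold $M$. Fix a finite atlas whose charts extend smoothly to neighborhoods of the closures of their domains. Fix $r_0>0$ such that every ball of radius $2r_0$ lies in the domain of a chart.

A \emph{$\delta$-loop of length $N$} is an $N$-periodic sequence $(x_k)_{k\in\ZZ}$ with $d(f(x_{k-1}),x_k)\le\delta$ for all $k$. For each $k$ modulo $N$, choose a chart containing $B(x_k,r_0)$. We identify points near $x_k$ with their coordinates, and we let $A_k$ be the matrix of $Df(x_k)$ in the charts of $x_k$ and $x_{k+1}$. For a sequence $v=(v_k)$ in $\CC^d$, put
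\[
(\cL v)_k=v_k-A_{k-1}v_{k-1},\qquad \|v\|=\sup_k|v_k|.
\]
If $|\zeta|=1$ and $v_{k+N}=\zeta v_k$ for all $k$, we call $v$ \emph{$\zeta$-periodic}.

\begin{defi}[Resonant loop]
Let $s>0$ be small. An $s^2$-loop is \emph{$s$-resonant} if, for some choice of charts and some $\zeta$ with $|\zeta|=1$, there is a nonzero $\zeta$-periodic sequence $v$ with $\|\cL v\|\le s\|v\|$.
\end{defi}

Another choice of charts only multiplies $s$ by a bounded factor. For $s=0$ the definition describes a nonhyperbolic periodic orbit. Near a homoclinic tangency there are $s$-resonant loops of length $O(|\log s|)$.

\begin{theo}[Criterion for zero Lyapunov exponents]\label{t.criterion}
Let $f\in\Diff^2(M)$. Suppose there is $\gamma>0$ such that, for all sufficiently small $s$, every $s$-resonant loop has length greater than $|\log s|^{1+\gamma}$. Then every chain transitive set of $f$ is uniformly hyperbolic or supports a nonhyperbolic ergodic measure.
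\end{theo}

This criterion involves no perturbation, no domination and no invariant volume. It reduces Theorem~\ref{t.main} to the following perturbation result.

\begin{theo}[Short resonant loops yield elliptic orbits]\label{t.elliptic}
Let $f\in\Diff^2_\omega(S)$. Suppose that for arbitrarily small $s$ there are $s$-resonant loops of length at most $|\log s|^{1.005}$. Then there are smooth Hamiltonian diffeomorphisms $\phi$, arbitrarily $C^2$-close to the identity, such that $\phi\circ f$ has an elliptic periodic orbit.
\end{theo}

Under the hypotheses of Theorem~\ref{t.main}, the conclusion of Theorem~\ref{t.criterion} fails. So its hypothesis fails for $\gamma=0.005$, and Theorem~\ref{t.elliptic} applies. This proves Theorem~\ref{t.main}.

\subsection{Discussion on the methods}

The constructions in \cite{GIKN} and \cite{BBD} build a nonhyperbolic measure by controlling orbits at larger and larger time scales. Theorem~\ref{t.criterion} runs an induction on scales in the opposite direction. We assume that all measures are hyperbolic and show that hyperbolic behavior spreads from each scale to the next with a summable loss of density. The scheme is modelled on the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}, with the absence of short resonant loops in the role of the Wegner estimate. The description of hyperbolicity by the invertibility of operators such as $\cL$ goes back to Mather \cite{Mat}.

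For Theorem~\ref{t.elliptic}, recall that a $C^2$-small perturbation supported in a ball of radius $R$ moves points by $o(R^2)$ and changes derivatives by $o(R)$. So we need points of the loop that are isolated at a scale larger than $s$. If the loop returns close to such a point, we cut it there and keep the shorter piece. Counting returns in order to make $C^2$-small perturbations is an idea of Ma\~n\'e \cite{Ma}.

In its simplest form this count is exactly critical, since a cut halves both the length and $|\log s|$. Two observations give the missing margin. First, the shorter piece is again resonant, and a displacement along the resonant direction costs only its square. Second, a single close return can be handled by interpolating between two points, as in the interpolation method of Kaloshin and Hunt \cite{KH}, while two close returns divide the length by three. The last step, which creates an eigenvalue of modulus one, is a version of the Birman--Schwinger principle.

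\subsection{Organization of the paper}

Theorem~\ref{t.criterion} is proved in Section~\ref{s.scales}. In Section~\ref{s.shortest} we select a shortest resonant loop and describe its close returns. In Section~\ref{s.elliptic} we turn this loop into an elliptic orbit. Throughout, $C$ denotes constants that may change from line to line. They never depend on the loop or on the scale.

\section{Hyperbolicity at all scales: proof of Theorem~\ref{t.criterion}}\label{s.scales}

In this section $f$ and $\gamma$ are as in Theorem~\ref{t.criterion}, and $\Lambda$ is a chain transitive set whose ergodic measures are all hyperbolic. We prove that $\Lambda$ is uniformly hyperbolic. We use two known results.

\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item\label{i.katok} (Katok \cite{Ka}; see \cite[Section~2]{BCS}.) Let $\mu$ be a hyperbolic ergodic measure of a $C^2$ diffeomorphism. There is a hyperbolic periodic orbit $O$ such that, for $\mu$-almost every $y$, the Pesin stable manifold $W^s(y)$ meets $W^u(O)$ and the Pesin unstable manifold $W^u(y)$ meets $W^s(O)$. If all exponents have the same sign, then $\mu$ is carried by a sink or a source, and $O$ is its support.
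\item\label{i.selgrade} (Sacker--Sell \cite{SS}, Selgrade \cite{Se}.) If no nonzero tangent vector over a chain transitive set has a bounded full orbit under $Df$, then the set is uniformly hyperbolic.
\end{enumerate}

\subsection{Scales and good points}

Put $\theta=1/(1+\gamma)$. Choose $\beta\in(\theta,1)$ and $a>1$ with $a\theta<\beta$. Starting from an integer $\ell_0\ge2$, define
\[
\ell_{j+1}=\lceil\ell_j^a\rceil,\qquad \delta_j=\exp(-\ell_j^\beta),\qquad K_j=\exp(\ell_{j+1}^\theta).
\]
Then $\log K_j=o(|\log\delta_j|)$. Apply the hypothesis with $s=1/K_j$. For large $j$, along every $\delta_j$-loop of length $N\le\ell_{j+1}$ we get
\begin{equation}\label{e.nonres}
\|v\|\le K_j\|\cL v\|\qquad\text{for every $N$-periodic sequence }v.
\end{equation}
In particular, $\cL$ is invertible on the finite-dimensional space of these sequences.

\begin{defi}[Good points]
Let $p$ be a hyperbolic periodic point. We denote by $G_j(p)$ the set of points $x\in M$ such that:
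\begin{enumerate}[label=G\arabic*),ref=G\arabic*,leftmargin=*]
\item\label{i.G1} there are $\delta_j$-chains of length at most $\ell_j$ from $p$ to $x$ and from $x$ to $p$;
\item\label{i.G2} every nonzero $v\in T_xM$ satisfies $|v|<\delta_j\max_{|k|\le\ell_j}|Df^k(v)|$.
\end{enumerate}
\end{defi}

Both conditions are open, so $G_j(p)$ is an open set.

\begin{lemm}[Typical points are good]\label{l.typical}
For every hyperbolic ergodic measure $\mu$ there is a hyperbolic periodic point $p$ such that $\mu(G_j(p))\to1$ as $j\to\infty$.
\end{lemm}

\begin{proof}
By Oseledets' theorem, for almost every $x$ there is $\chi>0$ such that
\[
\max\big(|Df^n(v)|,|Df^{-n}(v)|\big)\ge e^{\chi n}|v|
\]
for all large $n$ and all $v\in T_xM$. Since $|\log\delta_j|=o(\ell_j)$, condition (\ref{i.G2}) holds at $x$ for all large $j$.

Let $O$ be given by \ref{i.katok}, let $p\in O$, and put $n=\lfloor\ell_j/3\rfloor$. For almost every $y$, choose $z\in W^s(y)\cap W^u(O)$. The distances $d(f^{-n}(z),O)$ and $d(f^n(z),f^n(y))$ decay exponentially in $n$. Start at $p$, follow $O$ for at most one period, jump to $f^{-n}(z)$, follow the orbit of $z$, and end at $f^n(y)$. For large $j$ this is a $\delta_j$-chain of length at most $\ell_j$.

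Thus the measure of the set of points $y$ such that $f^n(y)$ is reached from $p$ in this way tends to $1$. By invariance, the measure of the set of points reached from $p$ tends to $1$. Chains that end at $p$ are obtained symmetrically.
\end{proof}

\subsection{From one scale to the next}

Define
\[
m_j=\Big\lceil 10\,\frac{\log\delta_{j+1}}{\log\delta_j}\Big\rceil,\qquad
\epsilon_j=\frac{30\,m_j\,\ell_j}{\ell_{j+1}}.
\]
We have $\epsilon_j=O\big(\ell_j^{-(a-1)(1-\beta)}\big)$, so $\sum_j\epsilon_j<\infty$.

\begin{lemm}[Many good points make a better point]\label{l.upgrade}
For every hyperbolic periodic point $p$ there is $j(p)$ with the following property. Let $j\ge j(p)$, $m=m_j$ and $x\in M$. Suppose there are integers $t_{-m}<\dots<t_m$ such that
\[
t_0=0,\qquad t_{i+1}-t_i\ge\ell_j,\qquad t_m-t_{-m}\le\ell_{j+1}/10,
\]
and $f^{t_i}(x)\in G_j(p)$ for all $i$. Then $x\in G_{j+1}(p)$.
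\end{lemm}

\begin{proof}
Write $\delta=\delta_j$ and $K=K_j$. Choose a multiple $W$ of the period of $p$ between $\ell_{j+1}/4$ and $\ell_{j+1}/2$. Form a loop by concatenating:
\begin{itemize}[leftmargin=*]
\item $W$ steps along the orbit of $p$;
\item a chain from $p$ to $f^{t_{-m}}(x)$, given by (\ref{i.G1});
\item the orbit of $x$ from time $t_{-m}$ to time $t_m$;
\item a chain from $f^{t_m}(x)$ to $p$, given by (\ref{i.G1}).
\end{itemize}
This is a $\delta$-loop $(y_k)$ of length at most $\ell_{j+1}$. We index it so that $y_k=f^k(x)$ for $t_{-m}\le k\le t_m$. It satisfies \eqref{e.nonres}.

\begin{clai}
Fix a constant $C_0$ and let $j$ be large. If a sequence $u$ satisfies $|(\cL u)_k|\le C_0\delta^{1/2}|u_{k-1}|$ for $t_{-m}<k\le t_m$, then
\[
|u_0|\le\delta_{j+1}^3\max\big(|u_{t_{-m}}|,|u_{t_m}|\big).
\]
\end{clai}

To prove the claim, put $b_i=|u_{t_i}|$. Fix $i$ with $|i|<m$, and let $U$ be the maximum of $|u_k|$ on $I=[t_{i-1},t_{i+1}]$. Extend $u|_I$ by zero to the rest of the loop and apply \eqref{e.nonres}. This gives
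\[
U\le CK\big(\delta^{1/2}U+\max(b_{i-1},b_{i+1})\big).
\]
Since $K\delta^{1/2}$ is small, we obtain $U\le CK\max(b_{i-1},b_{i+1})$.

Next, let $u'$ be the periodic sequence such that $\cL u'$ equals $\cL u$ for $t_{i-1}<k\le t_{i+1}$ and vanishes on the rest of the loop. Then $\|u'\|\le CK\delta^{1/2}U$, and $u-u'$ is an orbit of $Df$ over $I$. Condition (\ref{i.G2}) at time $t_i$ gives $|u_{t_i}-u'_{t_i}|\le C\delta U$. Therefore
\[
b_i\le CK^2\delta^{1/2}\max(b_{i-1},b_{i+1})\le\delta^{1/3}\max(b_{i-1},b_{i+1}).
\]
If $b_0>0$, these inequalities force $b_i$ to grow by a factor of at least $\delta^{-1/3}$ at each step on one side of $0$. Hence $b_0\le\delta^{m/3}\max(b_{-m},b_m)$. As $\delta^{m/3}\le\delta_{j+1}^3$, the claim follows.

\smallskip
Applied to $u_k=Df^k(v)$, the claim shows that $x$ satisfies (\ref{i.G2}) at scale $j+1$.

To obtain (\ref{i.G1}), we shadow the loop. A periodic sequence $z_k=y_k+w_k$ is an orbit of $f$ exactly when $\cL w=e+Q(w)$. Here $e_k=f(y_{k-1})-y_k$, and $Q$ is the Taylor remainder, whose Lipschitz constant on the ball of radius $R$ is at most $CR$. Since $K^2\delta$ is small, the contraction principle gives a solution with $\|w\|\le CK\delta\le\delta^{1/2}$.

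For $t_{-m}<k\le t_m$ we have $e_k=0$, so the claim applies to $w$. Thus $d(z_0,x)\le C\delta_{j+1}^3$. Moreover, $(z_k)$ stays $C\delta^{1/2}$-close to the hyperbolic orbit of $p$ for $W$ steps. So one of its points near the middle of this stretch is within $Ce^{-cW}$ of $p$, where $C$ and $c>0$ depend only on $p$. For large $j$ both distances are much smaller than $\delta_{j+1}$. The two arcs of $(z_k)$ between this point and $z_0$ give the chains required in (\ref{i.G1}).
\end{proof}

\begin{lemm}[The loss of density is summable]\label{l.density}
Let $j\ge j(p)$ be large, let $x\in M$, and let $I$ be an interval of $n\ge\ell_{j+1}$ integers. Then at most $\epsilon_jn$ times $t\in I$ satisfy $f^t(x)\in G_j(p)\smallsetminus G_{j+1}(p)$.
\end{lemm}

\begin{proof}
Split $I$ into at most $15n/\ell_{j+1}$ intervals, each with at most $\ell_{j+1}/10$ elements. In one of these intervals, list in increasing order the times at which the orbit is in $G_j(p)$. Suppose $t$ is neither among the first $m_j\ell_j$ nor among the last $m_j\ell_j$ times of the list. Taking every $\ell_j$-th time before and after $t$, we see that Lemma~\ref{l.upgrade} applies to $f^t(x)$. So each interval contains at most $2m_j\ell_j$ exceptions.
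\end{proof}

We increase $j(p)$ so that Lemma~\ref{l.density} holds for all $j\ge j(p)$.

\begin{prop}[Good points occur with bounded gaps]\label{p.gaps}
There are hyperbolic periodic points $p_1,\dots,p_\nu$ such that, for all large $J$, every orbit segment in $\Lambda$ with $\ell_J$ points meets $\bigcup_iG_J(p_i)$.
\end{prop}

\begin{proof}
Put $E_j=\sum_{i\ge j}\epsilon_i$, so that $E_j\to0$. Let $\mu$ be an invariant probability measure on $\Lambda$. There are countably many hyperbolic periodic points. Hence one point $p$ satisfies the conclusion of Lemma~\ref{l.typical} for a set of ergodic components of $\mu$ of positive weight. By Fatou's lemma, $\liminf_j\mu(G_j(p))>0$. So there is $j\ge j(p)$ with
\begin{equation}\label{e.open}
\mu(G_j(p))>E_j.
\end{equation}

Since $G_j(p)$ is open, \eqref{e.open} defines a weak-$*$ open set of probability measures. By compactness, finitely many of these sets, given by pairs $(p_i,j_i)$, cover the invariant measures on $\Lambda$. They then also cover the empirical measures of all sufficiently long orbit segments in $\Lambda$.

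Let $J$ be large and consider a segment with $\ell_J$ points. For some $i$, more than $E_{j_i}\ell_J$ of its times correspond to points of $G_{j_i}(p_i)$. Apply Lemma~\ref{l.density} for $j=j_i,\dots,J-1$. Fewer than $E_{j_i}\ell_J$ times are lost in total, so some point of the segment lies in $G_J(p_i)$.
\end{proof}

\subsection{End of the proof}

Suppose that $\Lambda$ is not uniformly hyperbolic. By \ref{i.selgrade}, there is a bounded nonzero orbit $v_k=Df^k(v_0)$ over an orbit $x_k=f^k(x_0)$ in $\Lambda$. After shifting and rescaling, we may assume that $|v_0|=1$ and $|v_k|\le2$ for all $k$.

Take $J$ large, and write $\ell=\ell_J$ and $\delta=\delta_J$. Call the points of $\bigcup_iG_J(p_i)$ good, and label each of them by one point $p_i$ for which it is good. By Proposition~\ref{p.gaps} there are times $-\ell\le t<0<t'\le\ell$ such that $x_t$ and $x_{t'}$ are good, with labels $p$ and $p'$. By (\ref{i.G2}),
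\begin{equation}\label{e.ends}
|v_t|\le2\delta,\qquad |v_{t'}|\le2\delta.
\end{equation}

We now join $p'$ to $p$ by a short chain. Take a chain in $\Lambda$ from $x_{t'}$ to $x_t$, of length at least $\ell$ and with very small jumps. Cut it into blocks of between $\ell$ and $2\ell$ steps, and replace each block by the orbit of its first point. The result is a $\delta$-chain from $x_{t'}$ to $x_t$ in which consecutive good points are at most $4\ell$ steps apart. By (\ref{i.G1}), the labels of two consecutive good points are joined by a $\delta$-chain of length at most $6\ell$. After erasing repeated labels, we find that either $p'=p$, or there is a $\delta$-chain from $p'$ to $p$ of length at most $6\nu\ell$.

Concatenate a chain from $p$ to $x_t$, the orbit from $x_t$ to $x_{t'}$, a chain from $x_{t'}$ to $p'$, and this last chain. We obtain a $\delta$-loop of length at most $(6\nu+4)\ell\le\ell_{J+1}$. Extend $(v_k)_{t\le k\le t'}$ by zero to the rest of the loop. By \eqref{e.ends}, this periodic sequence satisfies $\|\cL v\|\le C\delta\|v\|$. Since $K_J\delta_J\to0$, this contradicts \eqref{e.nonres}. Theorem~\ref{t.criterion} is proved. \qed

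\section{Close returns of a shortest resonant loop}\label{s.shortest}

From now on $f$ satisfies the hypothesis of Theorem~\ref{t.elliptic}. We use an atlas of Darboux charts. This is allowed, because changing the atlas multiplies $s$ by a bounded factor and we only need the consequence of the hypothesis stated in the next paragraph. In the charts, $\omega(u,v)=\langle Ju,v\rangle$, where $J$ is the rotation by $\pi/2$, and $A_k\in SL_2(\RR)$. We extend $\omega$ bilinearly to $\CC^2$.

\subsection{Choice of the loop}

Fix a small $\kappa>0$. By hypothesis there are $s$-resonant loops whose length $N$ satisfies
\begin{equation}\label{e.short}
N\le\kappa\,|\log s|^{1.01}.
\end{equation}
Among all such loops, for all values of $s$, choose one with the smallest $N$, and call it $(x_k)$. Since $N\ge1$, the number $s$ tends to $0$ with $\kappa$. Also $N\le|\log s|^2$. All statements below hold when $\kappa$ is small enough.

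We write $X=\tO(Y)$ if $|X|\le C|\log s|^CY$. Thus powers of $N$ are $\tO(1)$.

Link two points of the loop if their distance is at most $s^{1/10}$. The resulting components have diameter at most $Ns^{1/10}<r_0$, so we can use a single chart for each component. Whenever we subtract nearby points, we do so in this common chart. With these charts, $f(x_{k-1})-x_k=O(s^2)$, and there is a $\zeta$-periodic sequence $V$ with
\begin{equation}\label{e.V}
\|V\|=1,\qquad \|\cL V\|\le Cs.
\end{equation}

\subsection{Cutting a loop}

The next lemma says that resonance survives when the loop is cut at a close return. The two points may be $\rho$ apart in the resonant direction, but only $\rho^2$ apart in the transverse direction.

\begin{lemm}[Resonance is inherited]\label{l.cut}
Let $s^{0.6}\le\rho\le s^{0.3}$ and $0<n<N$. Suppose that a real sequence $v$ satisfies
\[
\|v\|=\tO(1),\qquad \|\cL v\|=\tO(\rho),\qquad |v_0|\ge\tfrac12,
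\]
and that
\[
x_n-x_0=\tO(\rho),\qquad \omega(v_0,x_n-x_0)=\tO(\rho^2).
\]
Then:
\begin{enumerate}[label={\upshape\alph*)},ref=\alph*,leftmargin=*]
\item\label{i.move} there is a real sequence $v'$ with $\|v'\|=\tO(1)$, $\|\cL v'\|=\tO(\rho)$ and $v'_n=v_0$;
\item\label{i.cut} there is an $s'$-resonant loop of length $n$ with $s'=\tO(\rho)$.
\end{enumerate}
\end{lemm}

By shifting indices, the lemma applies to any pair of distinct times.

\begin{proof}
Put $w_i=x_{i+n}-x_i$, with the convention $|w_i|=\infty$ if the two charts differ. This sequence is $N$-periodic. Write $w_0=\lambda v_0+e$ with $e\perp v_0$. Then $\lambda=\tO(\rho)$ and $e=\tO(\rho^2)$. Put
\[
R=\rho+|w_0|+2|\lambda|\,\|v\|,
\]
so that $\rho\le R=\tO(\rho)$. We distinguish two cases.

\smallskip\noindent
\emph{Case 1: $|w_i|\le R$ for all $i$.}
Then $A_{i+n}-A_i=\tO(\rho)$ for all $i$, and $v'_i=v_{i-n}$ proves (\ref{i.move}).

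The points $x_{i+jn}$, for $0\le j<N$, lie in one chart and within $NR$ of each other. Let $y_i$ be their average. The sequence $(y_i)$ is $n$-periodic. Averaging the Taylor expansion of $f$ at $y_i$ gives $f(y_i)-y_{i+1}=\tO(\rho^2)$.

Let $\cL_y$ be the operator of this loop. Since $y_i-x_i=\tO(\rho)$, we have $\|\cL_yV\|=\tO(\rho)$. The shift $\sigma$ by $n$ commutes with $\cL_y$, and $\sigma^NV=\zeta^nV$. Hence $V$ is the sum of the $N$ sequences
\[
V^\eta=\frac1N\sum_{j=0}^{N-1}\eta^{-j}\sigma^jV,\qquad \eta^N=\zeta^n.
\]
Each satisfies $\sigma V^\eta=\eta V^\eta$ and $\|\cL_yV^\eta\|=\tO(\rho)$, and one of them has norm at least $1/N$. This proves (\ref{i.cut}).

\smallskip\noindent
\emph{Case 2: $|w_i|>R$ for some $i$.}
Let $b^-<0<b^+$ be the times closest to $0$ at which $|w_i|>R$. By periodicity, $|b^\pm|<N$. On $[b^-,b^+]$ we have $|w_i|\le CR$, and therefore $w_{i+1}=A_iw_i+\tO(\rho^2)$ for $b^-\le i<b^+$. The sequence $q_i=w_i-\lambda v_i$ thus satisfies
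\[
q_0=\tO(\rho^2),\qquad q_i=\tO(\rho),\qquad q_{i+1}=A_iq_i+\tO(\rho^2),\qquad |q_{b^\pm}|\ge\rho/2.
\]

We use $q$ to truncate $v$. Since $A_i$ preserves $\omega$, the quantity $\omega(v_i,q_i)$ changes by $\tO(\rho^2)$ at each step. So $\omega(v_{b^\pm},q_{b^\pm})=\tO(\rho^2)$. In the plane, this means that $v_{b^\pm}$ is almost parallel to $q_{b^\pm}$:
\[
v_{b^\pm}=c^\pm q_{b^\pm}+\tO(\rho)\qquad\text{with }c^\pm=\tO(\rho^{-1}).
\]
Define
\[
\tilde v_i=
\begin{cases}
v_0 & \text{if } i=0,\\
v_i-c^+q_i & \text{if } 0<i<b^+,\\
v_i-c^-q_i & \text{if } b^-<i<0,\\
0 & \text{otherwise.}
\end{cases}
\]
The estimates above give $\|\tilde v\|=\tO(1)$ and $\|\cL\tilde v\|=\tO(\rho)$. At $i=0$ and $i=1$ this uses $c^\pm q_0=\tO(\rho)$. On the support of $\tilde v$ we have $A_{i+n}-A_i=\tO(\rho)$. So $v'_i=\tilde v_{i-n}$ proves (\ref{i.move}).

For (\ref{i.cut}), let $(y_i)$ be the $n$-periodic sequence with $y_i=x_i$ for $0\le i<n$. If $b^-\le i\le b^+$, then $y_i-x_i$ is, up to sign, a sum of at most $N$ terms $w_j$ with $b^-\le j\le b^+$. So $y_i-x_i=\tO(\rho)$ in this range, and consequently $\|\cL_y\tilde v\|=\tO(\rho)$. The jumps of the new loop are
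\[
f(y_{i-1})-y_i=\lambda v_0\,\mathbf 1_{n\ZZ}(i)+\tO(\rho^2).
\]

We remove the first term by sliding the loop along $\tilde v$. Put $u_i=\sum_{j\,:\,i+jn\ge0}\tilde v_{i+jn}$. This sequence is $n$-periodic and satisfies
\[
\|u\|=\tO(1),\qquad (\cL_yu)_i=v_0\,\mathbf 1_{n\ZZ}(i)+\tO(\rho).
\]
So the loop $y'_i=y_i+\lambda u_i$ has jumps $\tO(\rho^2)$. It is $\tO(\rho)$-close to $(y_i)$, so its operator satisfies $\|\cL_{y'}\tilde v\|=\tO(\rho)$.

Finally, for $|\eta|=1$ put $V^\eta_i=\sum_j\eta^{-j}\tilde v_{i+jn}$. Then $V^\eta_{i+n}=\eta V^\eta_i$ and $\|\cL_{y'}V^\eta\|=\tO(\rho)$. The average of $V^\eta_0$ over the unit circle is $v_0$, so $\|V^\eta\|\ge\frac12$ for some $\eta$. This proves (\ref{i.cut}).
\end{proof}

\subsection{Peaks are almost isolated}

\begin{defi}[Peaks]
A complex sequence $v$ is \emph{soft} if $\|v\|=1$ and $\|\cL v\|\le s^{0.6}$. A time $k$ with $|v_k|=1$ is a \emph{peak} of $v$. We denote by $P\subset\ZZ/N\ZZ$ the set of all peaks of soft sequences.
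\end{defi}

By \eqref{e.V}, the set $P$ is not empty.

\begin{prop}\label{p.peaks}
Let $k$ be a peak of a soft sequence $v$. There is at most one $k'\in\ZZ/N\ZZ$, different from $k$, with $|x_{k'}-x_k|\le s^{0.8}$. If it exists, then
\begin{equation}\label{e.transverse}
|\omega(v_k,x_{k'}-x_k)|\ge s^{1.02},
\end{equation}
and in particular $|x_{k'}-x_k|\ge s^{1.02}$.
\end{prop}

\begin{proof}
Let $u$ be the real or the imaginary part of $v$, chosen so that $|u_k|\ge\frac12$.

Suppose there are two such times. Together with $k$, they cut $\ZZ/N\ZZ$ into three arcs, and one arc has length $n\le N/3$. Take $\rho=s^{0.4}$. The three points are within $2\rho^2$ of each other. If the short arc does not start at $k$, use Lemma~\ref{l.cut}(\ref{i.move}) to replace $u$ by a sequence that takes the value $u_k$ at its starting time. Then Lemma~\ref{l.cut}(\ref{i.cut}) gives an $s^{0.39}$-resonant loop of length $n$. Since $0.39^{1.01}>1/3$, this loop satisfies \eqref{e.short}. This contradicts the minimality of $N$.

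Now suppose that $k'$ exists and \eqref{e.transverse} fails. Take $\rho=s^{0.51}$. Then $|x_{k'}-x_k|\le\rho$ and $|\omega(u_k,x_{k'}-x_k)|\le\rho^2$. One of the two arcs between $k$ and $k'$ has length $n\le N/2$. As before, Lemma~\ref{l.cut} gives an $s^{0.505}$-resonant loop of length $n$. Since $0.505^{1.01}>1/2$, we again contradict minimality.
\end{proof}

\section{From shortest loops to elliptic orbits: proof of Theorem~\ref{t.elliptic}}\label{s.elliptic}

We keep the loop chosen in Section~\ref{s.shortest}. We first close it into a periodic orbit, and then twist the derivative without moving the orbit.

\subsection{Two tools}

\begin{lemm}[Local linear perturbations]\label{l.bump}
Let $c\in\RR^2$ and $0<R\le1$, and let $X$ be a real traceless $2\times2$ matrix of small norm. There is a smooth Hamiltonian diffeomorphism $\phi$, supported in $B(c,R)$, such that $\phi(y)=c+e^X(y-c)$ on $B(c,R/3)$ and
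\[
\|\phi-\id\|_{C^1}\le C\|X\|,\qquad \|\phi-\id\|_{C^2}\le C\|X\|/R.
\]
\end{lemm}

\begin{proof}
Write $X=JQ$ with $Q$ symmetric. Fix a smooth function $\chi$, supported in the unit ball and equal to $1$ on $B(0,1/2)$. Put
\[
H(y)=\tfrac12\,\chi\big((y-c)/R\big)\,\langle Q(y-c),y-c\rangle.
\]
The vector field $J\nabla H$ has $C^1$ norm at most $C\|X\|$ and $C^2$ norm at most $C\|X\|/R$. Its time-one map has the required properties.
\end{proof}

For the second tool, give the space of $\zeta$-periodic sequences the Hermitian product obtained by summing over one period. Its norm differs from $\|\cdot\|$ by a factor of at most $\sqrt N$.

\begin{lemm}[Duality]\label{l.duality}
Let $(B_k)$ be an $N$-periodic sequence in $SL_2(\RR)$ with $\|B_k\|\le C$, and put $(\cL_Bv)_k=v_k-B_{k-1}v_{k-1}$. Let $(E_k)$ be an $N$-periodic sequence of real symmetric matrices, and put $(Ev)_k=E_kv_k$. Suppose that
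\[
\|v\|\le C\big(\alpha\|\cL_Bv\|+\alpha'\|Ev\|\big)
\]
for all $\zeta$-periodic $v$, where $\alpha,\alpha'>0$. Then every $\zeta$-periodic sequence $e$ can be written as
\[
e=\cL_Bu+JEa,\qquad \|u\|=\tO(\alpha\|e\|),\qquad \|a\|=\tO(\alpha'\|e\|),
\]
where $u$ and $a$ are $\zeta$-periodic and depend linearly on $e$. They are real if $\zeta=1$ and $e$ is real.
\end{lemm}

\begin{proof}
Since $B_k^TJ=JB_k^{-1}$, we have
\[
(\cL_B^*Jv)_k=Jv_k-B_k^TJv_{k+1}=-JB_k^{-1}(\cL_Bv)_{k+1}.
\]
Also $(JE)^*Jv=Ev$. So the adjoint of the map $T(u,a)=\alpha\cL_Bu+\alpha'JEa$ is injective, and its inverse on its image has norm $\tO(1)$. Therefore $T^*(TT^*)^{-1}$ is a right inverse of $T$ of norm $\tO(1)$.
\end{proof}

\subsection{Closing the loop}

\begin{prop}\label{p.closing}
There is a smooth Hamiltonian diffeomorphism $\phi_1$, with $\|\phi_1-\id\|_{C^2}=\tO(s^{0.18})$, such that $g_1=\phi_1\circ f$ has a periodic orbit $(z_k)$ of period $N$ satisfying
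\[
|z_k-x_k|\le s^{1.3},\qquad Dg_1(z_k)-A_k=\tO(s^{0.98}).
\]
\end{prop}

\begin{proof}
We first move all the jumps to the peaks. Let $E_k$ be the identity for $k\in P$ and zero otherwise. A periodic sequence of norm one either satisfies $\|\cL v\|>s^{0.6}$, or is soft and attains its norm on $P$. Hence
\[
\|v\|\le s^{-0.6}\|\cL v\|+\|Ev\|.
\]
We look for periodic sequences $u$ and $h$, with $h$ supported in $P$, such that
\begin{equation}\label{e.jumps}
f(x_{k-1}+u_{k-1})=x_k+u_k+h_k.
\end{equation}
This equation reads $\cL u+h=e+Q(u)$, where $\|e\|=O(s^2)$ and $Q$ is the Taylor remainder. On the ball $\|u\|\le s^{1.3}$, the map $Q$ has size $O(s^{2.6})$ and Lipschitz constant $O(s^{1.3})$. Lemma~\ref{l.duality} and the contraction principle give a solution with
\[
\|u\|=\tO(s^{1.4}),\qquad \|h\|=\tO(s^2).
\]
Put $z_k=x_k+u_k$.

It remains to send each point $z_k+h_k$ to $z_k$. Call these $N$ points markers. We treat the times $k\in P$ one after the other. At each step we move one marker and fix all the others. The $k$-th marker always stays within $s^{1.3}$ of $x_k$.

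Let $y=z_k+h_k$ be the marker to be moved. We choose a center $c$ and a radius $R$ as follows.
\begin{itemize}[leftmargin=*]
\item If another marker lies within $s^{0.8}/100$ of $y$, let $c$ be that marker and let $R=s^{0.8}/2$.
\item Otherwise, let $c$ be any point at distance $s^{0.8}/2000$ from $y$, and let $R=s^{0.8}/200$.
\end{itemize}
By Proposition~\ref{p.peaks}, in both cases $s^{1.02}/2\le|y-c|<R/3$, and $B(c,R)$ contains no marker other than $y$ and possibly $c$.

The action of $SL_2(\RR)$ on $\RR^2\smallsetminus\{0\}$ is transitive. By the inverse function theorem and scaling, there is a traceless $X$ with
\[
e^X(y-c)=z_k-c,\qquad \|X\|\le C\,\frac{|h_k|}{|y-c|}=\tO(s^{0.98}).
\]
Lemma~\ref{l.bump} gives a map that sends $y$ to $z_k$ and fixes all other markers. Its distance to the identity is $\tO(s^{0.98})$ in $C^1$ and $\tO(s^{0.18})$ in $C^2$.

Let $\phi_1$ be the composition of these maps. There are at most $N$ of them, so $\phi_1$ satisfies the same bounds. By \eqref{e.jumps}, $g_1(z_{k-1})=z_k$. The estimate for $Dg_1(z_k)$ follows from the $C^1$ bound on $\phi_1$ and the bound on $u$.
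\end{proof}

By Proposition~\ref{p.peaks}, a point $z_k$ with $k\in P$ differs from the other $N-1$ points. So $N$ is the minimal period.

\subsection{Twisting the derivative}

Put $B_k=Dg_1(z_k)$. We now define symmetric matrices $E_k$, which measure how much the derivative can be twisted at $z_k$.
\begin{itemize}[leftmargin=*]
\item Call $k\in P$ \emph{single} if all other points of the orbit are farther than $s^{0.96}$ from $z_k$. In this case put $E_k=s^{0.485}\,\mathrm{Id}$, and attach to $k$ the ball $B(z_k,s^{0.96}/2)$.
\item If $k\in P$ is not single, there is exactly one other point $z_{k'}$ within $s^{0.96}$ of $z_k$. Call $\{k,k'\}$ a \emph{pair}. Put $E_k=E_{k'}=s^{0.425}\,\Pi$, where $\Pi$ is the orthogonal projection onto the line normal to $z_{k'}-z_k$. Attach to the pair one ball $B(z_k,s^{0.8}/4)$.
\item At all other times put $E_k=0$.
\end{itemize}
By Proposition~\ref{p.peaks}, distinct pairs are disjoint, so this definition is consistent. The same proposition shows that the attached balls are pairwise disjoint, and that each contains no point of the orbit other than its single point or its pair.

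\begin{lemm}[Soft sequences feel the twist]\label{l.feel}
Every $\zeta$-periodic sequence $v$ satisfies
\[
\|v\|\le 2s^{-0.6}\|\cL_Bv\|+2s^{-0.485}\|Ev\|.
\]
\end{lemm}

\begin{proof}
We may assume that $\|v\|=1$ and $\|\cL_Bv\|\le s^{0.6}/2$. By Proposition~\ref{p.closing}, $v$ is then soft. Let $k$ be one of its peaks. If $k$ is single, then $|E_kv_k|=s^{0.485}$. If $k$ belongs to a pair $\{k,k'\}$, then \eqref{e.transverse} gives
\[
|\Pi v_k|=\frac{|\omega(v_k,z_{k'}-z_k)|}{|z_{k'}-z_k|}\ge\frac{s^{1.02}/2}{s^{0.96}}=\frac{s^{0.06}}2.
\]
Hence $|E_kv_k|\ge s^{0.485}/2$.
\end{proof}

For $\tau\in[-1,1]$, define
\[
T_k(\tau)=\big(\mathrm{Id}-\tfrac\tau2JE_k^2\big)^{-1}\big(\mathrm{Id}+\tfrac\tau2JE_k^2\big).
\]
Since $JE_k^2$ is traceless, $T_k(\tau)\in SL_2(\RR)$.

\begin{prop}\label{p.twist}
There are $\tau\in[-1,1]$ and a nonzero $\zeta$-periodic sequence $v$ such that $v_k=T_k(\tau)B_{k-1}v_{k-1}$ for all $k$.
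\end{prop}

\begin{proof}
If $\cL_B$ is not invertible on $\zeta$-periodic sequences, take $\tau=0$. Suppose it is invertible. Define the midpoint operator $(\cM v)_k=\frac12(v_k+B_{k-1}v_{k-1})$. The equation we want to solve is equivalent to
\begin{equation}\label{e.twisted}
\cL_Bv=\tau JE^2\cM v.
\end{equation}

For $\zeta$-periodic $u$ and $v$, and for each $k$,
\[
\omega\big(\overline{(\cM u)_k},(\cL_Bv)_k\big)+\omega\big(\overline{(\cL_Bu)_k},(\cM v)_k\big)
=\omega(\overline{u_k},v_k)-\omega(\overline{u_{k-1}},v_{k-1}).
\]
The right side sums to zero over a period. Substituting $\cL_Bu=Ja$ and $\cL_Bv=Ja'$, we find that $\cM\cL_B^{-1}J$ is Hermitian. So
\[
\Gamma=E\,\cM\,\cL_B^{-1}J\,E
\]
is Hermitian too.

We show that $\Gamma$ has large norm. By \eqref{e.V} and Proposition~\ref{p.closing}, $\|\cL_BV\|=\tO(s^{0.98})$. Lemmas~\ref{l.feel} and~\ref{l.duality} give
\[
\cL_BV=\cL_Bu+JEa,\qquad \|u\|=\tO(s^{0.38}),\qquad \|a\|=\tO(s^{0.495}).
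\]
Put $V'=V-u$. Then $\|V'\|\ge\frac12$ and $\cL_BV'=JEa=\tO(s^{0.92})$. Lemma~\ref{l.feel} gives $\|EV'\|\ge s^{0.485}/5$. Since $\cM V'=V'-\frac12\cL_BV'$, we obtain
\[
\|\Gamma a\|=\|E\cM V'\|\ge s^{0.485}/6.
\]
Comparing this with $\|a\|=\tO(s^{0.495})$, we see that the Hermitian operator norm of $\Gamma$ is greater than $1$.

Thus $\Gamma$ has a real eigenvalue $\lambda$ with $|\lambda|>1$. Let $a'$ be an eigenvector, and put $v=\cL_B^{-1}JEa'$. Then $E\cM v=\lambda a'$, so $v\ne0$ and
\[
\cL_Bv=JEa'=\lambda^{-1}JE^2\cM v.
\]
This is \eqref{e.twisted} with $\tau=1/\lambda$.
\end{proof}

\subsection{End of the proof}

Let $\tau$ be given by Proposition~\ref{p.twist}. In each attached ball, with center $z_k$, apply Lemma~\ref{l.bump} with $e^X=T_k(\tau)$ and $\|X\|\le C\|E_k\|^2$.

At a single time, the resulting map fixes $z_k$ and has derivative $T_k(\tau)$ there. Its $C^2$ distance to the identity is at most $Cs^{0.97}/s^{0.96}$.

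For a pair $\{k,k'\}$, we have $E_k(z_{k'}-z_k)=0$. So the map fixes both points and has derivative $T_k(\tau)=T_{k'}(\tau)$ at both. Its $C^2$ distance to the identity is at most $Cs^{0.85}/s^{0.8}$.

These maps have disjoint supports. Let $\phi_2$ be their composition. Then
\[
\|\phi_2-\id\|_{C^2}\le Cs^{0.01}.
\]
The diffeomorphism $g_2=\phi_2\circ\phi_1\circ f$ has the periodic orbit $(z_k)$, and $Dg_2(z_{k-1})=T_k(\tau)B_{k-1}$. By Proposition~\ref{p.twist}, $\zeta$ is an eigenvalue of $Dg_2^N(z_0)$. So the trace of this matrix lies in $[-2,2]$.

If the trace lies in $(-2,2)$, the orbit is elliptic. Otherwise we use that every matrix of $SL_2(\RR)$ with trace $\pm2$ is a limit of matrices with trace in $(-2,2)$. One more application of Lemma~\ref{l.bump}, centered at $z_0$, with a fixed small radius and arbitrarily small $X$, makes the orbit elliptic.

As $\kappa\to0$ we have $s\to0$, and the total perturbation tends to the identity in the $C^2$ topology. This proves Theorem~\ref{t.elliptic}, and with it Theorems~\ref{t.main} and~\ref{t.dichotomy}. \qed

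\end{document}
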